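\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSS}{PSS}
\newcommand{\Hbar}{\overline{\Ham}}

\begin{document}

\title{Hamiltonian homeomorphisms of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atallah and Shelukhin asked whether their theorems on Hamiltonian diffeomorphisms of finite order hold for Hamiltonian homeomorphisms. We prove two results of this kind on every closed rational symplectic manifold, with no condition on the first Chern class. First, the fixed point set of a Hamiltonian homeomorphism of $p$-power order has the same total mod $p$ Betti number as the manifold. Thus the homological Arnold conjecture, which fails for general Hamiltonian homeomorphisms, holds for these maps with equality. Second, a non-trivial Hamiltonian homeomorphism of finite order exists only if the manifold is geometrically uniruled. The main tool is a Smith-type inequality in filtered Floer cohomology that ignores short bars and therefore survives uniform limits.
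\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Hamiltonian symmetries of a closed symplectic manifold $(M,\om)$ are constrained in two ways. Their fixed point sets are as large as Smith theory permits, a phenomenon going back to Frankel \cite{Fr} for circle actions. They also force $M$ to be covered by holomorphic spheres, as McDuff \cite{McD} proved for circle actions.

Both constraints persist for finite cyclic groups of diffeomorphisms. Polterovich \cite{Po} showed that $\Ham(M,\om)$ is torsion-free when $\pi_2(M)=0$. Atallah and Shelukhin \cite{AS} proved the same for Calabi--Yau and negative monotone manifolds. On monotone manifolds they showed that elements of prime order are homologically minimal, and that their existence implies uniruledness. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} recently proved the uniruledness statement for all closed symplectic manifolds.

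It is asked in \cite[Section 1.1]{AS} whether these results extend to the group $\Hbar(M,\om)$ of \emph{Hamiltonian homeomorphisms}, that is, homeomorphisms which are uniform limits of Hamiltonian diffeomorphisms. Two difficulties are identified there. The proofs use the linearization at fixed points, and they use a Smith inequality for barcodes which is unstable in the $C^0$-topology. There is also a reason to doubt any fixed point statement: Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1} constructed a Hamiltonian homeomorphism with a single fixed point on every closed connected symplectic manifold of dimension at least four. The closest earlier results for homeomorphisms that we know concern aspherical manifolds, where torsion does not occur. See Wang \cite{Wa} for surfaces, and Shelukhin \cite{Sh3}, who uses barcodes and power operations in all dimensions.

We extend both constraints to homeomorphisms of all closed \emph{rational} symplectic manifolds, meaning those for which $\langle[\om],\pi_2(M)\rangle$ is discrete.

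Our proofs use no linearization. We show that the identity of the low energy Floer complex of $\phi$ factors, after a Frobenius twist, through a complex built from boundedly many copies of the Floer complex of $\phi^p$. This gives a Smith inequality in which short bars can be discarded. It loses a factor that is polynomial in $\dim M$. Total Betti numbers are multiplicative, so the loss disappears when the inequality is applied to the powers $M^k$.

The composition of the equivariant product and coproduct used here comes from Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ}. The use of the quantum Steenrod power of the point class follows \cite{Sh1,CGG,AS,BSWX}. To handle $C^0$-small maps we combine the product trick of \cite{BHS2}, Seyfaddini's shifting argument \cite{Sey}, and the Floer theory of nearby Lagrangians. Related $C^0$-estimates appear in \cite{Sh2,Ka}.

\subsection{Main results}

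Manifolds are connected, and the cohomology of a closed subset is \v{C}ech cohomology.

\subsubsection{Fixed points}

\begin{thm}\label{thm:fix}
Let $(M,\om)$ be a closed rational symplectic manifold. If the order of $\phi\in\Hbar(M,\om)$ is a power of a prime $p$, then
\[ \dim H^*(\Fix(\phi);\F_p)=\dim H^*(M;\F_p). \]
In particular, $\phi$ has at least $\dim H^*(M;\F_p)$ fixed points.
\end{thm}

We do not assume that $\phi$ is locally linear, or that the approximating diffeomorphisms have finite order. Frankel's theorem now has a $C^0$ version.

\begin{cor}\label{cor:circle}
If $S^1$ acts continuously by Hamiltonian homeomorphisms on a closed rational symplectic manifold $M$, then $\dim H^*(M^{S^1};\Q)=\dim H^*(M;\Q)$.
\end{cor}

\subsubsection{Holomorphic spheres}

We call $(M,\om)$ \emph{geometrically uniruled} if, for every compatible almost complex structure $J$, every point lies on a non-constant $J$-holomorphic sphere.

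\begin{thm}\label{thm:uni}
Let $(M,\om)$ be a closed rational symplectic manifold. If $\Hbar(M,\om)$ contains a non-trivial element of finite order, then $(M,\om)$ is geometrically uniruled.
\end{thm}

\begin{cor}\label{cor:proj}
Let $M$ be a smooth complex projective variety that is not uniruled, with a K\"ahler form $\om$ in a rational class. Then $\Hbar(M,\om)$ is torsion-free. Hence $SL(k,\Z)$, $k\ge2$, and compact Lie groups have no non-trivial continuous actions on $M$ by Hamiltonian homeomorphisms.
\end{cor}

Our answer to the question of \cite{AS} is not complete. We do not treat irrational symplectic classes, fixed point sets for orders other than prime powers, or the metric estimates of \cite{AS}. Theorem~\ref{thm:uni} also does not assert that a rational Gromov--Witten invariant is non-zero.

\section{Preliminary material}

\subsection{Basic setup}\label{sec:setup}

Fix a prime $p$. Coefficients are in $\F_p$ unless stated otherwise. Let $(N,\om)$ be a closed symplectic manifold of dimension $2n$ with $\langle[\om],\pi_2(N)\rangle\subset\rho\Z$, where $\rho>0$. Put
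\[ L=2n(p-1), \]
and let $\mu\in H^{2n}(N)$ be Poincar\'e dual to a point.

Hamiltonians are not normalized. The Hamiltonians $H\#G$, $\overline H$ and $H^{(k)}$ generate the product, inverse and $k$-th iterate of the corresponding flows. Two Hamiltonians are \emph{equivalent} if they have the same mean value and their flows are homotopic with fixed endpoints. The equivalence classes form a group. On it, the norm $\int_0^1\max_N|H_t|\,dt$ induces Hofer's bi-invariant pseudo-metric, denoted by $\dist$.

Lifting the flow lifts a Hamiltonian diffeomorphism to any regular cover. This lift commutes with deck transformations, and it has a fixed point because contractible periodic orbits exist. If $\psi_i\to\id$ uniformly, these lifts also tend to the identity. Indeed, each is a deck transformation composed with a uniformly small lift, and the fixed point forces that deck transformation to be trivial.

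\subsection{Weighted complexes}

Let $\Lambda$ be the Novikov field of series $\sum c_jT^{\lambda_j}$ with $c_j\in\F_p$ and real $\lambda_j\to\infty$. Let $\nu$ be its valuation and $\Lambda_0=\{\nu\ge0\}$.

A \emph{weighted complex} is a $\Z/2$-graded free $\Lambda_0$-complex of finite rank whose basis elements $x$ carry weights $w(x)\in\R/\rho\Z$. The monomial $T^\lambda x$ has weight $w(x)-\lambda$, and the differential must preserve weights. An element is \emph{homogeneous} if all its monomials have the same weight and parity. By \cite{UZ}, a weighted complex $C$ has a homogeneous basis $\{x_i,y_i,z_j\}$ in \emph{normal form}:
\[ dy_i=T^{\beta_i}x_i,\qquad dx_i=dz_j=0. \]
The pair $(x_i,y_i)$ is a bar of length $\beta_i$, and $z_j$ is a bar of infinite length. The largest $\beta_i$ is denoted by $\beta(C)$, so $T^{\beta(C)}$ kills the torsion of $H(C)$.

Let $\Sigma_\delta(C)$ be the multiset of weights of the basis elements belonging to bars of length greater than $\delta$. These elements, and the corresponding elements of the dual basis, are cocycles modulo $T^\delta$. For $I\subset\R/\rho\Z$, we write $I^{+r}$ for its closed $r$-neighborhood.

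We call $C$ and $C'$ \emph{$\eps$-interleaved with shift $c$} if there are homogeneous chain maps $f:C\to C'$ and $g:C'\to C$ as follows. The map $f$ changes weights by an amount within $\eps$ of $-c$, and both compositions are homotopic to $T^\sigma$ for some $0\le\sigma\le\eps$. The same definition applies modulo $T^\kappa$. Interleavings compose, and their errors and shifts add.

\subsection{Floer theory}\label{sec:floer}

We use the following facts from the Floer theory with $\F_p$ coefficients of Bai and Xu \cite{BX}; see also \cite{BSWX}. For the earlier constructions under positivity assumptions see \cite{HS,Se,SZ,Wi}.

\begin{enumerate}
\item[(F1)] A non-degenerate Hamiltonian $H$ has a weighted complex $C(H)$. Its basis consists of the contractible $1$-periodic orbits, with their actions as weights, and a trajectory of energy $E$ is counted with the factor $T^E$. There is an isomorphism $\PSS:H^*(N;\Lambda)\to H(C(H))\otimes\Lambda$. If $\dist(H,H')<\sigma$, then $C(H)$ and $C(H')$ are $2\sigma$-interleaved with shift $0$. The weights of the infinite bars depend continuously on $H$.

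\item[(F2)] The point class acts by a chain map $\mu:C(H)\to C(H)$. It commutes with continuation maps up to homotopy and corresponds under $\PSS$ to the quantum product with $\mu$.

\item[(F3)] Suppose that $H^{(p)}$ is also non-degenerate, and let $e_k$ be the standard generator of $H^k(B\Z/p)$. Dividing the $\Z/p$-equivariant complexes by the terms with $k>L$ gives weighted complexes
\[ K^\otimes(H)=\bigoplus_{k=0}^L C(H)^{\otimes p}e_k,\qquad K(H)=\bigoplus_{k=0}^L C(H^{(p)})e_k. \]
Their differentials are the ordinary ones, up to sign, plus terms that increase $k$. The equivariant pants product $\mathcal P:K^\otimes(H)\to K(H)$ is a weight-preserving chain map. For a cocycle $a$ of pure parity, put $P(a)=\mathcal P(a^{\otimes p}e_0)$.

The equivariant PSS map identifies $H(K(H))\otimes\Lambda$ with $\bigoplus_kH^*(N;\Lambda)e_k$. It respects the filtration by $k$ and induces $\PSS$ on the graded pieces. If $a$ represents $\PSS(\alpha)$, then $P(a)$ corresponds to the quantum Steenrod power $QSt_p(\alpha)$, up to a non-zero scalar.
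\end{enumerate}

Suppose that, for some compatible $J$, some point of $N$ lies on no non-constant $J$-sphere. Representing $\mu$ by that point leaves only constant curves, so that
\begin{equation}\label{eq:nonuni}
\mu*H^*(N;\Lambda)=\Lambda\mu,\qquad QSt_p(\mu)\in\F_p^\times\cdot\mu\,e_L .
\end{equation}

A non-constant holomorphic sphere has area at least $\rho$. Moduli spaces of smaller energy therefore have no sphere bubbles and no isotropy. Modulo $T^\rho$, the virtual counts above thus agree, up to the usual homotopies, with counts defined by classical transversality. All our arguments with holomorphic curves take place in this range. In particular, if $F$ is a Morse function and $t>0$ is small, then $C(tF)$ is at low energy the Morse complex, weighted by the critical values of $tF$. We abbreviate $\Sigma_\delta(C(H))$ to $\Sigma_\delta(H)$.

\subsection{Graphs and nearby Lagrangians}\label{sec:graphs}

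Write $\Gamma(\phi)\subset N^-\times N$ for the graph of $\phi$. The graph construction identifies Floer cylinders for $H\#G$ with strips bounded by $\Gamma(\phi_H)$ and $\Gamma(\phi_G^{-1})$ \cite{BPS,LZ}. The action of $\mu$ becomes a point constraint on the boundary. Orientations are defined using the background class $w_2(N)\times1$ \cite{WW}.

A disk with boundary on a graph doubles to a sphere in $N$, so its area lies in $\rho\Z$. Consequently, modulo $T^\rho$, we may compute this Lagrangian complex and the action of $\mu$ with any generic compatible almost complex structure on $N^-\times N$.

We need two results on a closed connected exact Lagrangian $\Gamma\subset T^*N$.
\begin{enumerate}
\item[(N1)] In the Fukaya category over $\F_p$ with background class $w_2(N)$, the Lagrangian $\Gamma$, with any relative spin structure, is isomorphic up to a shift to the zero section equipped with a rank one local system \cite{FSS,Ab,Kr}.
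\item[(N2)] There is a Lipschitz function $h$ on $N$ with $(x,dh_x)\in\Gamma$ for almost every $x$ \cite{AOS}.
\end{enumerate}

\section{A stable Smith inequality}

\subsection{Counting long bars}

\begin{lma}\label{lma:count}
Let $C$ be a weighted complex. Let $K=\bigoplus_{k=0}^{l}(C/T^\kappa)e_k$ have a weight-preserving differential $D=d+\Delta$, where $d$ is the differential of $C$ up to sign on each summand and $\Delta$ increases $k$. Let $v_1,\dots,v_s$ be homogeneous cocycles of $K$ with weights in $I$. Let $v'_1,\dots,v'_s$ be cocycles of the dual complex with $v'_j(v_i)=\pm T^\sigma\delta_{ij}$. If $\sigma+(2l+2)\delta<\kappa$, then
\[ s\le(l+1)\cdot\#\big(\Sigma_\delta(C)\cap I^{+(\sigma+l\delta)}\big). \]
\end{lma}

\begin{proof}
Put $C$ in normal form. Lift $\Delta$ and the $v_i$ homogeneously to $\Lambda_0$, and lift the $v'_j$ arbitrarily. Then $D^2$, $Dv_i$ and $v'_jD$ have valuation at least $\kappa$.

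Let $\pi$ be the projection onto the bars of length greater than $\delta$. On each remaining bar put $hx_i=\pm T^{-\beta_i}y_i$, and let $h$ vanish on the other basis elements, with signs chosen so that $dh+hd=1-\pi$. Then $h$ preserves weights and has valuation at least $-\delta$. Since $\Delta$ increases $k$, the operators
\[ A=(1+h\Delta)^{-1},\qquad B=(1+\Delta h)^{-1} \]
are finite sums of valuation at least $-l\delta$. Put $h'=Ah=hB$. We have the identity
\[ 1-A\pi B=Dh'+h'D-AhD^2hB, \]
as one checks by multiplying by $1+h\Delta$ on the left and $1+\Delta h$ on the right. Evaluate it on $v_i$ and $v'_j$. Each term on the right has valuation at least $\kappa-(2l+2)\delta>\sigma$. Hence, up to terms of valuation greater than $\sigma$,
\[ \pm T^\sigma\delta_{ij}=\sum_x b_{ix}\,v'_j(Ax). \]
Here $x$ runs over the basis of the image of $\pi$, and $b_{ix}$ is the coefficient of $x$ in $Bv_i$.

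Every exponent in $b_{ix}$ is at least $-l\delta$ and is congruent to $w(x)-w(v_i)$ modulo $\rho$. If $w(x)\notin I^{+(\sigma+l\delta)}$, it follows that $\nu(b_{ix})>\sigma+l\delta$. The term indexed by such an $x$ may therefore be omitted. The remaining terms form a matrix of rank $s$, so there are at least $s$ of them.
\end{proof}

\begin{cor}\label{cor:stab}
Suppose that $C$ and $C'$ are $\eps$-interleaved with shift $c$ modulo $T^\kappa$, and that $2\eps<\kappa$. Then for every $I$,
\[ \#(\Sigma_\kappa(C)\cap I)\le\#\big(\Sigma_{\kappa/4}(C')\cap(I-c)^{+2\eps}\big). \]
\end{cor}

\begin{proof}
For the basis elements $x$ counted on the left, apply Lemma~\ref{lma:count} with $l=0$ to the cocycles $f(x)$ and $x^*\circ g$.
\end{proof}

\subsection{Product and coproduct}

Reflecting the domain of $\mathcal P$ defines the equivariant coproduct $\mathcal C:K(H)\to K^\otimes(H)$ modulo $T^\rho$, as in \cite{SZ}. On the subcomplex $C(H^{(p)})e_L$ it is the ordinary $p$-fold coproduct $\mathcal C_0$.

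Let $\kappa\le\rho$, and let $a'$ be a cocycle of pure parity in the dual of $C(H)/T^\kappa$. Define a functional on $K(H)/T^\kappa$ by
\[ P'(a')(v)=(a')^{\otimes p}\big(\text{coefficient of $e_L$ in }\mathcal Cv\big). \]
It is a cocycle, because $(a')^{\otimes p}$ is invariant under cyclic permutation and we work in characteristic $p$.

\begin{prop}\label{prop:pair}
For every cocycle $a\in C(H)/T^\kappa$ of pure parity,
\[ P'(a')\big(P(a)\big)=\pm a'(a)^p\pmod{T^\kappa}. \]
\end{prop}

\begin{proof}
The domain of $\mathcal P$ is the $p$-fold cyclic cover of the cylinder with one branch point. Gluing it to the domain of $\mathcal C$ gives the cover with two branch points of opposite monodromies. The Hamiltonian term is the pull-back of $H_t\,dt$, which is flat. The component of $\mathcal C\mathcal P$ from $e_0$ to $e_k$ counts rigid solutions on this surface. The auxiliary data vary equivariantly over a $k$-dimensional space of parametrized gradient lines in $B\Z/p$.

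Let both branch points tend to $(0,0)$. This deformation is $\Z/p$-equivariant and keeps the Hamiltonian term flat. The limit surface consists of $p$ cylinders, each attached at $(0,0)$ to a sphere with no Hamiltonian term. At energy below $\rho$ this sphere is constant, and hence regular, and there is no other bubbling. By compactness and gluing, $\mathcal C\mathcal P$ is homotopic to the map $\Pi$ counting $p$-tuples $(u_1,\dots,u_p)$ of Floer cylinders for $H$ with
\[ u_1(0,0)=\dots=u_p(0,0). \]

On all the cylinders we use the same regular translation-invariant almost complex structure. The matching condition is made transverse by a small equivariant perturbation on the sphere, depending on the gradient line. This amounts to perturbing the diagonal $N\subset N^p$. Sufficiently small perturbations create no negative powers of $T$, here or along the deformation, since $k\le L$ and the possible exponents form a discrete set.

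The diagonal has codimension $L$, so a rigid configuration satisfies
\[ k+\sum_j\operatorname{ind}(u_j)=L. \]
A regular Floer cylinder has non-negative index, and has index zero only if it is stationary. For $k=L$, all the $u_j$ are therefore stationary. Distinct orbits have distinct initial points, so the $u_j$ all lie over one orbit $x$. The count there is the Euler class of the normal representation of the diagonal. This is the sum of $n$ copies of each non-trivial character of $\Z/p$, and its Euler class is $((p-1)!)^ne_L=\pm e_L$.

Thus the component of $\Pi$ from $e_0$ to $e_L$ sends $x^{\otimes p}$ to $\pm x^{\otimes p}$ and kills the other basic tensors. The sign depends at most on the parity of $x$. Writing $a=\sum a_xx$, we obtain $\pm\sum_x(a_x\,a'(x))^p=\pm a'(a)^p$.
\end{proof}

\begin{prop}\label{prop:smith}
Let $q=p^m$, let $H^{(q)}$ be non-degenerate, and let $0<\kappa\le\rho$. Put $\kappa_j=\kappa/(4L+4)^j$. Then for every $I\subset\R/\rho\Z$,
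\[ \#(\Sigma_\kappa(H)\cap I)\le(L+1)^m\,\#\big(\Sigma_{\kappa_m}(H^{(q)})\cap(qI)^{+q\kappa}\big). \]
\end{prop}

\begin{proof}
Let $a_i$ be the basis elements counted on the left, and let $a_i'$ be their duals. The cocycle $P(a_i)$ of $K(H)/T^\kappa$ has weight $p\,w(a_i)$. Proposition~\ref{prop:pair} gives $P'(a_j')(P(a_i))=\pm\delta_{ij}$. Lemma~\ref{lma:count}, with $l=L$ and $\sigma=0$, now gives
\[ \#(\Sigma_\kappa(H)\cap I)\le(L+1)\,\#\big(\Sigma_{\kappa_1}(H^{(p)})\cap(pI)^{+\kappa/4}\big). \]
Apply this $m$ times. The total enlargement is $\sum_{j<m}p^{m-1-j}\kappa_j/4\le q\kappa$.
\end{proof}

\section{Floer complexes and uniform limits}

Let $M$ be closed and rational. Let $M'\to M$ be the regular cover with deck group $Q=H_1(M;\Z)\otimes\Z/(p-1)$. From now on,
\[ N=M'\times M',\qquad N_0=M\times M. \]
Every rank one $\F_p$-local system on $N_0$ becomes trivial on $N$.

\begin{prop}\label{prop:small}
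Let $\psi_i\in\Ham(M,\om)$ tend uniformly to the identity. Let $S_i$ be the lift to $N$ of a Hamiltonian on $N_0$ generating $\psi_i\times\psi_i^{-1}$. There exist $0<\kappa_*\le\rho$, shifts $c_i\in\R/\rho\Z$ and positive numbers $\eps_i\to0$ such that the following holds for large $i$.

Let $F$ be a Morse function on $N$, and let $t>0$ be sufficiently small, depending only on $F$. If $H$ is non-degenerate and $\dist(H,S_i\#tF)<\sigma$, then $C(H)$ and $C(tF)$ are $(2\sigma+\eps_i)$-interleaved with shift $c_i$ modulo $T^{\kappa_*}$. The interleaving maps commute with $\mu$ up to homotopy.
\end{prop}

It is important that $c_i$ does not depend on $F$ or $t$.

\begin{proof}
\emph{Step 1: a Hofer-small modification.} We work on $N_0$, writing $S_i$ also for the Hamiltonian there. In a product of two copies of a Darboux chart, the exchange of the factors is unitary. Hence there are a small ball $B_0\subset M$ and a Hamiltonian $X$ on $N_0$ whose time-one map $\chi$ satisfies $\chi(x,y)=(y,x)$ on $B_0\times B_0$. Following \cite{BHS2}, put $\hat\psi_i=\psi_i\times\id$ and
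\[ \gamma_i=\hat\psi_i\,\chi\,\hat\psi_i^{-1}\chi^{-1}. \]
Then $\gamma_i\to\id$ uniformly. For large $i$ we have $\gamma_i=\psi_i\times\psi_i^{-1}$ on a fixed ball $B\Subset B_0\times B_0$. Moreover, $\gamma_i$ is generated by $Y_i=(X\circ\hat\psi_i^{-1})\#\overline X$, and $\dist(Y_i,0)\to0$ by the uniform continuity of $X$.

Choose a Morse function $f_0$ on $N_0$ whose critical points all lie in a ball $B'\Subset B$. As in \cite{Sey}, choose $t_i\to0$ so slowly that $\phi_{t_if_0}$ moves each point outside $B'$ farther than $\gamma_i^{-1}(\psi_i\times\psi_i^{-1})$ moves any point. Let $\theta_i$ be the time-one map of
\[ S_i'=\overline{Y_i}\#S_i\#t_if_0. \]
Then $\dist(S_i',S_i)\to0$ and $\theta_i\to\id$ uniformly. For large $i$, we have $\theta_i=\phi_{t_if_0}$ on $B'$, and the fixed points of $\theta_i$ are exactly the critical points of $f_0$.

\emph{Step 2: the graph is exact.} Identify a neighborhood of the diagonal with a disk bundle in $T^*N_0$. The graph $\Gamma_i=\Gamma(\theta_i)$ lies in the disk bundle of radius $r_i\to0$, and its projection to $N_0$ is a homotopy equivalence. Let $\alpha_i\in H^1(N_0;\R)$ be its Liouville class.

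For a loop $\ell$, the number $\pm\alpha_i(\ell)$ is the area of the cylinder of short geodesics from $\ell$ to $\theta_i\ell$. The Hamiltonian isotopy sweeps out another such cylinder, of area zero. Together they form a torus. One generator of this torus is contractible, because the lift of $\theta_i$ to the universal cover is uniformly small. The torus therefore represents a spherical class, and $\alpha_i(\ell)\in\rho\Z$.

Now translate $\Gamma_i$ by a closed $1$-form of class $-\alpha_i$ and apply (N2). We find a bounded representative of $\alpha_i$ with norm at most $r_i$ almost everywhere. Thus the periods of $\alpha_i$ on fixed generators of $H_1(N_0;\Z)$ tend to zero. It follows that $\alpha_i=0$ for large $i$.

\emph{Step 3: an interleaving in the cotangent bundle.} Give $\Gamma_i$ the relative spin structure carried from the diagonal by the isotopy. By (N1), there are mutually inverse Floer classes between $\Gamma_i$ and the zero section with some rank one local system. Lift these classes to $T^*N$, where the local system becomes trivial. Denote the lift of $\Gamma_i$ by $\widetilde\Gamma_i$.

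The intersections of $\Gamma_i$ with the zero section lie over the connected set $B'$, where $\theta_i=\phi_{t_if_0}$. For a suitable primitive on $\Gamma_i$, their actions are therefore the critical values of $t_if_0$, up to a common sign. So both Floer classes have representatives with filtration levels $O(t_i)$. Their products are cohomologous to the units with no further loss, since the self-Floer complex of an exact Lagrangian is concentrated at action zero.

As in \cite{KS}, multiplication by these cocycles interleaves $CF(\widetilde\Gamma_i,\Gamma')$ and $CF(0_N,\Gamma')$ for every closed exact $\Gamma'$. The error is $O(t_i)$, uniformly in $\Gamma'$. Moving a marked point along the boundary on $\Gamma'$ shows that these maps commute up to homotopy with the point class of $\Gamma'$. We take $\Gamma'=\Gamma(\phi_{tF}^{-1})$, perturbed by an arbitrarily small amount if transversality requires it.

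\emph{Step 4: comparison with $N^-\times N$.} Fix almost complex structures on $T^*N$ and on $N^-\times N$ which agree on the disk bundle. For large $i$ and small $t$, all our Lagrangians lie in the bundle of half the radius. By the monotonicity lemma, there is a $\kappa_*>0$ such that strips of energy below $\kappa_*$ stay in the disk bundle. It is independent of $i$ and $tF$. All intersection points correspond to contractible orbits, by Section~\ref{sec:setup}. Modulo $T^{\kappa_*}$, Section~\ref{sec:graphs} therefore identifies the two complexes of Step 3 with $C(S_i'\#tF)$ and $C(tF)$, compatibly with $\mu$.

It remains to compare the weights. Let $S$ be a Hamiltonian with uniformly small time-one map. Close the trajectory of $x$ by a short geodesic, and let $h_S(x)\in\R/\rho\Z$ be the action of the resulting loop. By Stokes' formula, $h_S$ is a primitive on $\Gamma(\phi_S)$ of a fixed $1$-form near the diagonal. That form differs from the Liouville form, with the appropriate sign, by an exact form. The Hamiltonian action at a point of $\widetilde\Gamma_i\cap\Gamma'$ is $h_{S_i'}-h_{-tF}$. It thus differs from the action in Step 3 only by a constant $c_i$, determined by the primitive chosen on $\Gamma_i$.

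Finally, compose with the interleaving between $C(H)$ and $C(S_i'\#tF)$ given by (F1).
\end{proof}

For any other limit, the point class acts trivially at low energy.

\begin{lma}\label{lma:point}
Let $H_i$ be non-degenerate Hamiltonians on $N$ whose time-one maps converge uniformly to $\Phi\ne\id$. There is a $\delta_*>0$ such that, for large $i$, the map $\mu:C(H_i)\to C(H_i)$ is null-homotopic modulo $T^{\delta_*}$.
\end{lma}

\begin{proof}
Choose $x$ with $\Phi(x)\ne x$. A fixed ball about $(x,x)$ is disjoint from $\Gamma(\phi_{H_i})$ for large $i$. Compute $\mu$ by counting strips between this graph and the diagonal whose boundary passes through $(x,x)$. We use small generic perturbations of one fixed almost complex structure. Each such strip leaves the ball, and within the ball its boundary lies on the diagonal. The monotonicity lemma bounds its energy below independently of $i$.
\end{proof}

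\section{Proofs of the main theorems}

Let $\phi\in\Hbar(M,\om)$ have order $q=p^m$. Choose $\phi_i\in\Ham(M,\om)$ converging uniformly to $\phi$, with $\phi_i^q$ non-degenerate. After passing to a subsequence, their Hamiltonian lifts to $M'$ converge to a lift $\phi'$ of $\phi$ which commutes with $Q$. The deck transformation $(\phi')^q$ is a limit of maps with fixed points, so it is the identity. Put
\[ \Phi=\phi'\times(\phi')^{-1}:N\to N. \]
Let $H_i$ be the lift of a Hamiltonian generating $\phi_i\times\phi_i^{-1}$, and let $\Phi_i\to\Phi$ be its time-one map. Proposition~\ref{prop:small} applies with $\psi_i=\phi_i^q$ and $S_i=H_i^{(q)}$.

\subsection{Proof of Theorem \ref{thm:fix}}

Put $Z=\Fix(\Phi)$, $b=\dim H^*(Z)$ and $r=\dim H^*(N)$. By classical Smith theory, $b\le r$ \cite{Bo,Br}. We first prove that
\begin{equation}\label{eq:poly}
r\le\frac{8(L+1)^m}{\delta}\,b,\qquad\text{where }\ \delta=\frac1{400\,q\,(4L+4)^m}.
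\end{equation}
Set $\eta=\delta/100$, so that $1/\eta$ is an integer.

\emph{Step 1: a function adapted to $Z$.} Choose a continuous $\Phi$-invariant function $g\ge0$ vanishing exactly on $Z$, and put $U_s=\{g<s\}$. Then $H^*(Z)=\varinjlim H^*(U_s)$. For $s'<s$, the restriction $H^*(U_s)\to H^*(U_{s'})$ has finite rank, since it factors through a compact submanifold with boundary. Its rank is therefore at most $b$ when $s'$ is small enough.

Choose $s_0>s_1>\dots>s_{1/\eta}>0$ such that each restriction from $U_{s_j}$ to $U_{s_{j+1}}$ has rank at most $b$. Let $\tau$ be the piecewise linear function with $\tau(s_j)=-j\eta$, extended by constants. Then $G_0=\tau\circ g$ is invariant, takes values in $[-1,0]$, and equals $-1$ near $Z$. Choose a smooth function $G$ equal to $-1$ near $Z$, and a Morse function $F$, both within $\eta$ of $G_0$.

We claim that, in the sublevel barcode of $F$, the bars longer than $\delta$ have at most $4b/\delta$ endpoints below $-1/4$. A bar with such an endpoint contains an interval
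\[ [a,a+\delta/2]\subset[-1-\eta,-1/4+\delta],\qquad a\in\tfrac\delta2\Z. \]
There are at most $2/\delta$ such intervals. Since $\delta/2=50\eta$, for each of them there is a $j$ with
\[ \{F\le a\}\subset U_{s_{j+1}}\subset U_{s_j}\subset\{F\le a+\delta/2\}. \]
So at most $b$ bars contain it, which proves the claim.

\emph{Step 2: moving the actions.} Fix $t_0>0$ small, and then take $i$ large. Let $w_1,\dots,w_r$ be the weights of the infinite bars of $C(H_i)$.

Outside an open neighborhood of $Z$ on which $G=-1$, the displacement of $\Phi$ is bounded below. Hence, for $0\le t\le3t_0$, the map $\Phi_i\phi_{tG}$ has the same fixed points and linearizations as $\Phi_i$. All the actions are shifted by $-t$. There are finitely many actions modulo $\rho$, so by continuity the infinite bars of $C(H_i\#tG)$ have weights $w_j-t$.

Call $j$ \emph{good for $t$} if $q(w_j-t)-c_i$ is at distance greater than $qt/3$ from $0$ in $\R/\rho\Z$. This fails exactly when $qw_j-c_i\in[2qt/3,4qt/3]$. For $t=t_0$ and $t=3t_0$ these intervals are disjoint. Fix whichever of these two values of $t$ makes at least $r/2$ indices good.

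\emph{Step 3: passing to the $q$-th iterate.} The Hamiltonian $(H_i\#tG)^{(q)}$ is equivalent to
\[ S_i\#(tG\circ\Phi_i^{q-1})\#\cdots\#(tG\circ\Phi_i)\#tG. \]
Since $G_0$ is invariant, $\max|G\circ\Phi_i^j-F|<3\eta$ for $0\le j<q$ and large $i$. Let $H$ be a small perturbation of $H_i\#tG$ with $H^{(q)}$ non-degenerate. We may assume that the good indices remain good, and that
\[ \dist(H^{(q)},S_i\#qtF)<3qt\eta. \]
By Proposition~\ref{prop:small}, $C(H^{(q)})$ and $C(qtF)$ are $\eps$-interleaved with shift $c_i$ modulo $T^{\kappa_*}$, where $\eps=7qt\eta$.

Apply Proposition~\ref{prop:smith} with $\kappa=t/100$ to the set $I$ of good weights. Here $\kappa_m=4qt\delta$, so $2\eps<\kappa_m\le\kappa_*$, and Corollary~\ref{cor:stab} applies as well. Together they give
\[ r/2\le(L+1)^m\,\#\big(\Sigma_{qt\delta}(qtF)\cap(qI-c_i)^{+(q\kappa+2\eps)}\big). \]
Since $q\kappa+2\eps<qt/12$, each weight counted on the right is at distance greater than $qt/4$ from $0$. As $F\le\eta$, it comes from an endpoint below $-1/4$ of a bar of $F$ longer than $\delta$. Step 1 now proves \eqref{eq:poly}.

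\emph{Step 4: removing the constant.} We have $r=(\dim H^*(M'))^2$ and $b=(\dim H^*(\Fix\phi'))^2$. Apply \eqref{eq:poly} to $\phi^{\times k}$ on the rational manifold $M^k$, whose associated cover is $(M')^k$. By the K\"unneth formula,
\[ (\dim H^*(M'))^{2k}\le Ck^{2m}\,(\dim H^*(\Fix\phi'))^{2k}, \]
with $C$ independent of $k$. Taking roots and letting $k\to\infty$ gives
\begin{equation}\label{eq:cover}
\dim H^*(M')\le\dim H^*(\Fix\phi').
\end{equation}

\emph{Step 5: descent.} On the fiber over a fixed point of $\phi$, the map $\phi'$ acts as an element of $Q$ of order dividing $q$. This element is trivial, since $|Q|$ is prime to $p$. Thus $\Fix\phi'$ is the full preimage of $\Fix\phi$.

The direct image of the constant sheaf on $M'$ is the sum of the $\phi$-equivariant rank one local systems $\mathcal L_\xi$, for $\xi\in\operatorname{Hom}(Q,\F_p^\times)$. The Smith inequality with sheaf coefficients \cite{Br} gives
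\[ \dim H^*(\Fix\phi;\mathcal L_\xi)\le\dim H^*(M;\mathcal L_\xi) \]
for each $\xi$. Summing over $\xi$ and comparing with \eqref{eq:cover}, we see that all these inequalities are equalities. The case of trivial $\xi$ is the theorem. \qed

\subsection{Proof of Theorem \ref{thm:uni}}

Replacing $\phi$ by a power, we may assume that it has prime order $q=p$. Suppose that $M$ is not geometrically uniruled. Then neither is $N$, as one sees using a lifted product almost complex structure. So \eqref{eq:nonuni} holds.

Fix a small $\eps>0$, take $i$ large, and put $C=C(H_i^{(p)})$. Apply Proposition~\ref{prop:small} with $tF$ very small. It shows that $C$ is $\eps$-interleaved modulo $T^{\kappa_*}$ with $H^*(N)\otimes\Lambda_0$, taken with zero differential. The interleaving maps $f$ and $g$ commute with $\mu$ up to homotopy, and $fg=T^\sigma$ with $\sigma\le\eps$.

\emph{Step 1: all finite bars are short.} By Corollary~\ref{cor:stab}, $\#\Sigma_{3\eps}(C)\le\dim H^*(N)$. The infinite bars already account for this many elements. Hence $\beta:=\beta(C)\le3\eps$.

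\emph{Step 2: the point class of $C$ is nearly a multiple of $\mu v$.} The element $g(1)$ is a cocycle modulo $T^{\kappa_*}$. Deleting its $y_j$-components in a normal form gives a cocycle $v\in C$ congruent to $g(1)$ modulo $T^{\kappa_*-\beta}$.

Let $y\in H(C)$ generate the intersection of the line $\Lambda\cdot\PSS(\mu)$ with $H(C)/\text{torsion}$. By (F2) and \eqref{eq:nonuni}, $[\mu v]=\lambda y$ modulo torsion, for some $\lambda\in\Lambda_0$. Multiplying by $T^\beta$ and applying $f$ gives
\[ T^{\beta+\sigma}\mu=T^\beta\lambda f(y)\pmod{T^{\kappa_*-\beta}}. \]
If $7\eps<\kappa_*$, it follows that $\nu(\lambda)\le\eps$. Consequently, for every $Y\in H(C)$ whose image over $\Lambda$ lies in $\Lambda\cdot\PSS(\mu)$,
\begin{equation}\label{eq:div}
T^{\beta+\eps}Y\in\Lambda_0\cdot[\mu v].
\end{equation}

\emph{Step 3: the power of the point class.} Using a normal form of $C(H_i)$, choose a cocycle $a\in C(H_i)$ representing a multiple of $\PSS(\mu)$, and a dual cocycle $a'$ with $a'(a)=1$. Both can be taken of pure parity.

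Let $K_j$ be the quotient of $K(H_i)$ consisting of the terms with $k\le j$. There are exact sequences
\[ 0\to Ce_j\to K_j\to K_{j-1}\to0. \]
By (F3), $H(Ce_j)\to H(K_j)$ is injective after tensoring with $\Lambda$. Induction on $j$ then shows that $T^{(j+1)\beta}$ kills the torsion of $H(K_j)$.

By (F3) and \eqref{eq:nonuni}, the class of $P(a)$ over $\Lambda$ is a multiple of $\PSS(\mu)e_L$. Its image in $H(K_{L-1})$ is therefore torsion. Hence $T^{L\beta}[P(a)]=Ye_L$ for some $Y\in H(C)$, and by the same injectivity $Y$ is a multiple of $\PSS(\mu)$ over $\Lambda$. With \eqref{eq:div} we get
\[ T^{(L+1)\beta+\eps}[P(a)]=\lambda'\,[\mu v\,e_L],\qquad\lambda'\in\Lambda_0. \]

\emph{Step 4: the contradiction.} Reduce modulo $T^\rho$ and apply $P'(a')$. Proposition~\ref{prop:pair} gives
\[ \pm T^{(L+1)\beta+\eps}=\lambda'\,(a')^{\otimes p}\big(\mathcal C_0(\mu v)\big)=\lambda'\,(a')^{\otimes p}\big((\mu\otimes1\otimes\dots\otimes1)\,\mathcal C_0v\big). \]
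The second equality is obtained by moving the marked point from the input to the first output. Since $\Phi\ne\id$, Lemma~\ref{lma:point} shows that the right-hand side vanishes modulo $T^{\delta_*}$, where we may take $\delta_*\le\rho$. Thus $\delta_*\le(3L+4)\eps$. But $\delta_*$ does not depend on $i$, and $\eps$ is arbitrarily small. This contradiction proves the theorem. \qed

\subsection{Proofs of Corollaries \ref{cor:circle} and \ref{cor:proj}}

A continuous circle action on a closed manifold has finitely many orbit types, and its fixed point set has finitely generated integral cohomology \cite{Bo}. For large primes $p$ we therefore have $M^{\Z/p}=M^{S^1}$, and the mod $p$ Betti numbers of $M$ and of $M^{S^1}$ equal the rational ones. Corollary~\ref{cor:circle} follows from Theorem~\ref{thm:fix}.

A very general point of a non-uniruled projective manifold lies on no rational curve. Theorem~\ref{thm:uni} then shows that $\Hbar(M,\om)$ is torsion-free. Finally, $SL(k,\Z)$ is generated by elements of finite order, and such elements are dense in every compact Lie group. This proves Corollary~\ref{cor:proj}. \qed

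\end{document}
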